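# Heegaard–Floer Homology Is the Stable Homology of Contact Structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chains on spaces of contact structures assemble into a dg category for each oriented surface. Inverting one class, the Massey product of a bypass triangle, makes every bypass triangle distinguished. We prove that the resulting invariant of a closed or sutured 3-manifold is its Heegaard–Floer homology. Thus Floer homology is the stable homology of the homotopy fiber of the map from contact structures to plane fields.

## 1. Introduction

This paper shows that the Heegaard–Floer homology of a 3-manifold can be read off from the topology of its space of contact structures. The description involves neither holomorphic curves nor Heegaard diagrams. It extends to codimension 2, where it assigns to every surface a dg category in which bypass triangles are distinguished.

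### 1.1. Contact categories and Floer homology

The contact category of a surface $\Sigma$ was introduced by K. Honda and, independently, by K. Walker [HT, W]. Its objects are dividing sets and its morphisms are tight contact structures on $\Sigma\times[0,1]$. K. Honda and Y. Tian embedded the category of a disk in a triangulated category [HT]. D. Mathews identified the homology of the strands algebra with an algebra of contact structures [Ma]. B. Cooper made bypass triangles distinguished by formally adjoining generators, in order to compare contact topology and Floer theory as extended field theories [C]. Behind all of this work lies the following question.

**Question 1.1.** Can Heegaard–Floer homology be constructed from contact structures alone?

Isotopy classes of tight structures are not enough, since some manifolds carry none. We use instead the whole space of contact structures, including the overtwisted ones. Y. Eliashberg's $h$-principle describes this space only when an overtwisted disk is held fixed [E1]. T. Vogel showed that this hypothesis cannot be dropped for one contact structure on $S^3$ [V], and E. Fernández found a class of structures for which it can [F]. J. Muñoz-Echániz constructed a map from the homology of the space of contact structures to monopole Floer homology [ME]. We will show that the stable failure of the $h$-principle is measured exactly by Floer homology.

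### 1.2. Summary of main results

Let $k=\mathbb F_2$. Suppose that $M$ is a compact connected oriented 3-manifold whose boundary, if any, is convex with dividing set $\Gamma$. For a plane field $\eta$, write $\operatorname{Cont}(M,\eta)$ for the homotopy fiber over $\eta$ of the inclusion of contact structures into plane fields, both fixed near $\partial M$. Write $\eta+w$ for the result of changing $\eta$ in a ball by $w\in\pi_3(S^2)=\mathbb Z$.

Two consecutive moves in a bypass triangle compose to a point of a contractible space. The three moves therefore determine a loop of contact structures on the ball, with a homology class $t$. Connected sum with $t$ defines the *stable homology*
$$\mathbb H_d(M,\eta)=\operatorname*{colim}_j\ \widetilde H_{d+j}\big(\operatorname{Cont}(M,\eta+j);k\big).$$

**Theorem A.** *For every connected balanced sutured manifold $(M,\Gamma)$, every closed connected oriented 3-manifold $Y$ and every plane field $\eta$, there are isomorphisms of relatively $\mathbb Z$-graded vector spaces*
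$$\mathbb H_*(M,\eta)\cong\underline{SFH}_*(-M,-\Gamma,\mathfrak s_\eta),\qquad \mathbb H_*(Y,\eta)\cong\underline{\widehat{HF}}_*(-Y,\mathfrak s_\eta).$$

Here $\mathfrak s_\eta$ is the $Spin^c$ structure of $\eta$. The underline denotes totally twisted coefficients $k[H_2]$, and may be ignored when $H_2=0$. In particular, a rational homology sphere is an L-space over $k$ if and only if $\mathbb H_*(Y,\eta)$ is one-dimensional for every $\eta$. The stable homology of a knot complement in $S^3$ with two meridional sutures is knot Floer homology.

**Theorem B.** *Let $\Sigma$ be a compact connected oriented surface, closed or with marked boundary. Inverting $t$ in the chains on its topological contact category gives a dg category $\mathcal X(\Sigma)$ with the following properties.*

1. *Overtwisted objects and morphisms vanish, and bypass triangles are distinguished.*
2. *The homology of $\mathcal X(\Sigma)(x,y)$ is the twisted sutured Floer homology of $-(\Sigma\times[0,1])$, with the sutures and $Spin^c$ structure determined by $x$ and $y$.*
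3. *If $M=M_1\cup_\Sigma M_2$, then $M_1$ and $M_2$ determine $\mathcal X(\Sigma)$-modules whose derived tensor product has homology $\mathbb H_*(M,\eta)$.*

Section 2 collects three algebraic lemmas. Section 3 constructs the topological contact categories and shows how to cut a manifold along a surface or drill out a curve. Section 4 introduces $t$.

Section 5 contains the central argument, which computes the stable homology of the ball. The Hochschild cohomology of the category of a disk is dual to a homology group of the complement of a Legendrian unknot. By Legendrian approximation, this cohomology disappears as the number of marked points grows. The limiting category is therefore rigid, and can be compared with the category of Honda and Tian by obstruction theory.

In Section 6 we drill an arc through each region of a nice Heegaard diagram, following Z. Li, F. Ye and J. Baldwin [LY, BLY]. We fill the arcs back in by a direct limit of the kind studied by J. Etnyre, D. S. Vela-Vick and R. Zarev [EVZ]. The minimal model of the resulting filtered complex is the Floer complex.

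We do not determine a range in which the colimit is attained, nor do we prove that the isomorphisms are natural. We also do not identify the higher products of $\mathcal X(\Sigma)$ with those of the strands algebra for general $\Sigma$.

## 2. Algebraic constructions

This section contains the homological algebra used later. Differentials lower degree, tensor products are derived and $HH$ denotes Hochschild (co)homology.

**Lemma 2.1.** *Let $\mathcal A$ and $\mathcal Y$ be dg categories over $k$ with $H_j\mathcal A=0$ for $j<0$. Let $\phi:H_0\mathcal A\to H_0\mathcal Y$ be a functor and set $\mathcal N_j=H_j\mathcal Y(\phi-,\phi-)$. Suppose that $HH^i(\mathcal A,\mathcal N_j)=0$ for $i\ge2$ and $j\ge1$. Then $\phi$ lifts to an $A_\infty$-functor, and any two lifts induce the same maps on homology.*

*Proof.* Pull $\mathcal Y$ back to the objects of $\mathcal A$ and replace it by $\tau_{\ge0}\mathcal Y$. Stage $j$ of its Postnikov tower is a square-zero extension by $\mathcal N_j$, placed in degree $j$ [T]. The obstruction to lifting through this stage lies in $HH^{j+2}(\mathcal A,\mathcal N_j)$, and two lifts differ by a class in $HH^{j+1}(\mathcal A,\mathcal N_j)$. So a compatible system of lifts exists, and it is unique up to homotopy at each stage. ∎

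**Lemma 2.2.** *Let $\theta_i:C_i\to C_{i+1}$, $i\in\mathbb Z$, be chain maps over $k$, and let $dh_i=\theta_{i+1}\theta_i$. Suppose that each Massey product $\tau_i=\theta_{i+2}h_i+h_{i+1}\theta_i$ is a quasi-isomorphism. Then $(h_1,\theta_2):\operatorname{Cone}(\theta_1)\to C_3$ is a quasi-isomorphism which carries $\theta_3$ to the projection followed by $\tau_1$.*

*Proof.* The map $h_{i+2}h_i$ is a homotopy from $\tau_{i+1}\theta_i$ to $\theta_{i+3}\tau_i$. If $x\in C_i$ is a cycle and $\theta_ix=dy$, then $\tau_i[x]=\theta_{i+2}[h_ix+\theta_{i+1}y]$. Since the maps $\tau$ are invertible, $[x]$ lies in the image of $\theta_{i-1}$. So the sequence of homology groups is exact. The statement about $\theta_3$ holds by the homotopy $h_2$, and the five lemma finishes the proof. ∎

Let $\Theta=\bigoplus_{a\in\mathbb Z^\ell}\Theta_a$ be a dg module over $k[U_1,\dots,U_\ell]$, where $U_i$ raises $a_i$ by one and preserves homological degree. Write $\operatorname{gr}_a\Theta$ for the part in multidegree $a$ of the iterated cone of all the $U_i$.

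**Lemma 2.3.** *Suppose that $\omega:\mathbb Z^\ell\to\mathbb Z$ is linear with positive coefficients, and that $\Theta_a$ is acyclic for $\omega(a)\ll0$. Then $\Theta$ is quasi-isomorphic to a semi-free module whose differential vanishes modulo the $U_i$. Its generators in multidegree $a$ form a basis of $H_*(\operatorname{gr}_a\Theta)$.*

*Proof.* Build the module by induction on $\omega(a)$. In multidegree $a$, adjoin a basis for the homology of the cone of the map to $\Theta_a$ constructed so far. ∎

## 3. Topological contact categories

In this section we construct the categories and prove two cutting theorems. Convex surface theory is used as in [G, H]. Legendrian corners are allowed, and are rounded when we speak of the dividing set of a boundary. Contact structures are positive and cooriented, and all equivalences of spaces are weak. Coefficients may be taken in $\mathbb Z$ or $k$ until Section 4.2.

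### 3.1. Graded contact structures

Fix a plane field $\eta$ on $M$. A *grading* of a contact structure is a homotopy of plane fields from it to $\eta$. Thus $\operatorname{Cont}(M,\eta)$ is the space of graded contact structures extending a fixed graded germ along $\partial M$. A non-constant grading of the germ can be absorbed into $\eta$ as a collar. Set
$$E(M)=E(M,\eta)=\widetilde C_*(\operatorname{Cont}(M,\eta)).$$
For disconnected $M$, we define $E(M)$ to be the tensor product over the components.

**Theorem 3.1** (Y. Eliashberg [E1, E2]).

1. *For connected $M$, the inclusion of contact structures into plane fields, both fixed near $\partial M$ and near an overtwisted disk, is an equivalence.*
2. *A ball with convex boundary and connected dividing set has a unique tight contact structure up to isotopy relative to the boundary.*

By (1), $\operatorname{Cont}(M,\eta)$ has exactly one overtwisted component. It is contractible if the boundary germ is overtwisted, for instance if $M$ is a ball with disconnected dividing set.

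**Lemma 3.2.** *Let $B\subset\operatorname{int}M$ carry a graded Darboux ball. The inclusion of the structures which extend it into $\operatorname{Cont}(M,\eta)$ is an equivalence.*

*Proof.* Evaluation at the center of $B$ maps both contact structures and plane fields to $S^2$. In each case the homotopy fiber is the space of those which are standard on $B$. For contact structures this is Darboux's theorem with parameters. Now take homotopy fibers over $\eta$. ∎

### 3.2. Categories and modules

Let $\Sigma$ be a compact connected oriented surface. Near a boundary circle with $2n\ge2$ marked points, give $\Sigma\times\mathbb R$ the contact form
$$\cos(n\varphi)\,ds+\sin(n\varphi)\,dz. \tag{3.1}$$
Here $\varphi$ runs along the circle, $s$ is normal to it and $z\in\mathbb R$. Fix a $z$-invariant plane field $\eta$ extending this germ. This choice selects one Euler class.

**Definition 3.3.** The objects of the *topological contact category* are the $z$-invariant graded contact structures on $\Sigma\times\mathbb R$ which extend (3.1). They form a discrete set. The morphisms from $x$ to $y$ form the space of graded contact structures on $\Sigma\times[0,l]$, $l\ge0$, which agree with $x$ and $y$ near the ends and with (3.1) near the side. Composition is stacking.

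Let $\mathcal K(\Sigma)$ be the dg category of singular chains, and let $\mathcal C(\Sigma)$ be its Drinfeld quotient [D] by the overtwisted objects.

If $o$ is an overtwisted object, then all morphism spaces to and from $o$ are contractible. Hence $o$ represents the constant module, and
$$\mathcal C(\Sigma)(x,y)\simeq E(\Sigma\times[0,1];x,y).$$
Modules over $\mathcal C(\Sigma)$ are the $\mathcal K(\Sigma)$-modules which are acyclic on $o$. Their tensor products may be computed over either category.

A *window* of $M$ is a face $\Sigma\subset\partial M$ with a collar in which $\eta$ is invariant and the side has the form (3.1). Let the boundary germ on the window be a variable object. Stacking then makes $E(M)$ a $\mathcal C(\Sigma)$-module, and disjoint windows give commuting actions.

### 3.3. Cutting along a surface

**Proposition 3.4.** *Let $\Sigma\subset M$ be properly embedded, with a collar as above, and let $M'$ be $M$ cut along $\Sigma$. Gluing gives a quasi-isomorphism*
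$$\mathcal C(\Sigma)\otimes_{\mathcal C(\Sigma)\otimes\mathcal C(\Sigma)^{op}}E(M')\simeq E(M)$$
*of modules over the remaining windows.*

*Proof.* A *cut* of $\xi\in\operatorname{Cont}(M,\eta)$ consists of three things:

- an object $x$;
- a contact embedding $e$ of a slab $(\Sigma\times[-\epsilon,\epsilon],x)$ into the open collar, which is a vertical translation near $\partial\Sigma$ and takes $\Sigma\times0$ to a graph;
- a homotopy between the grading of $x$ and the grading induced by $e$.

Smooth embeddings of this shape form a contractible space, which identifies $e^*\eta$ with $\eta$.

Let $Y_p$ be the space of structures with $p+1$ disjoint cuts in increasing order. By Gray stability, every cut of $\xi$ extends continuously to nearby structures. Convex graphs are dense, so cuts exist, and above any finite set of cuts there is another. These are the hypotheses of the flag complex criterion of S. Galatius and O. Randal-Williams [GRW, Thm. 6.2], which gives $|Y_\bullet|\simeq\operatorname{Cont}(M,\eta)$.

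By isotopy extension, $Y_p$ fibers over the contractible space of $p+1$ disjoint slabs. So we may require the slabs to be horizontal. What remains is the cyclic bar construction of the topological contact category with coefficients in $\operatorname{Cont}(M')$.

Now take chains. The bimodule $C_*\operatorname{Cont}(M')$ is built by extensions from $E(M')$, the constant bimodule and, if $M'=M_1\sqcup M_2$, the two bimodules $E(M_i)\otimes(\text{constant})$. The constant module is represented by $o$. Therefore the last two contribute nothing, and the constant bimodule contributes the homology of a point. ∎

### 3.4. Drilling out a curve

Let $L_1\subset M$ be a knot, or an arc with endpoints on $\Gamma$. Give a tube $N_1$ around it a graded contact structure which makes it the standard neighborhood of a Legendrian curve. Choose successive stabilizations $L_{j+1}\subset N_j$ with standard neighborhoods $N_{j+1}\subset N_j$, so that each sign occurs infinitely often. Let $\operatorname{Cont}_j\subset\operatorname{Cont}(M,\eta)$ consist of the structures which extend the given one on $N_j$.

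The next proposition is a form of the parametric Fuchs–Tabachnikov theorem; see [CP, §4] and [Mu]. We include a proof because we need it for arcs.

**Proposition 3.5.** *The map $\operatorname{hocolim}_j\operatorname{Cont}_j\to\operatorname{Cont}(M,\eta)$ is an equivalence.*

*Proof.* Standard neighborhoods can be shrunk by contact isotopies, so it is equivalent to fix a structure on $N_j$ or only near $L_j$. Let $\xi_p$ be a family parameterized by a disk $P$, whose restriction to $\partial P$ lies in some $\operatorname{Cont}_j$. After renumbering, $j=1$. We will deform it, as a map of pairs, into a later $\operatorname{Cont}_j$.

Graded contact structures on $N_1$, constrained only near $\partial M$, form a contractible space. Indeed, $N_1$ can be compressed towards its core. For a given 1-form along the core, the contact condition is an open half-space in the normal derivatives. So there are paths $\xi_{p,\tau}$ of graded contact structures on $N_1$ from the standard one to $\xi_p$, which are constant for $p\in\partial P$.

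**Claim.** For some $j$ there are embeddings $\iota_{p,\tau}:L_j\to N_1$ which are Legendrian for $\xi_{p,\tau}$, start at the inclusion, and are fixed near $\partial M$.

Assume the claim. Extend the $\iota_{p,\tau}$ to germs of contact embeddings and then to smooth isotopies $\phi_{p,\tau}$ of $M$. The structure $\phi_{p,\tau}^*\xi_p$ is standard near $L_j$ when $\tau=1$ or $p\in\partial P$. The triangle of structures $\iota_{p,\tau}^*\xi_{p,\tau'}$, $\tau\le\tau'$, is constant on the diagonal and over $\partial P$. It shows that the gradings near $L_j$ can be made standard as well. This is the required deformation.

To prove the claim, divide $[0,1]$ into intervals on which the planes of $\xi_{p,\tau}$ turn by less than a right angle. Suppose that $\iota$ has been constructed up to the start $\tau_0$ of one interval. During this interval the curve $\iota_{p,\tau_0}(L_j)$ is never normal to the contact planes. So it has charts, smooth in $(p,\tau)$, in which the contact form is $dz-y\,dx$ and the curve is $\{y=0,\ z=f(x)\}$. Here $f'=0$ when $\tau=\tau_0$ and near the endpoints. For a knot, $f'$ is periodic.

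Given $\epsilon>0$, choose embedded fronts $Z_v$, depending smoothly on $v\in\mathbb R$, as follows. The front $Z_v$ is invariant under translation by $(1,v)$, is horizontal where it passes through the origin, and has slopes smaller than $\epsilon$ in absolute value. Each period contains one ascending and one descending zigzag. To construct the family, start from $Z_0$. As $v$ increases, shrink the descending zigzag and then stretch the ascending one horizontally. Outside the tiny descending zigzag the height is then monotone, so the front stays embedded. The case $v<0$ is symmetric.

Divide the curve into $N$ equal blocks. Over each block use one rescaled period of $Z_v$, where $v$ is the mean slope of $f$ on the block. For small $\epsilon$ and large $N$, the resulting Legendrian curves are uniformly close to the given ones. They are embedded, because after rescaling each is locally close to a single $Z_v$. At $\tau_0$ they are stabilizations of a type independent of $p$. Apply the same stabilization to the part of the isotopy already constructed. Since both signs occur infinitely often, a further stabilization of the whole family starts at a curve which is Legendrian isotopic to some later $L_{j'}$. This extends $\iota$ over the interval. ∎

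## 4. Stable contact categories

In this section the class $t$ is defined and inverted. By a theorem of Y. Huang [Hu], the three moves of a bypass triangle change the homotopy class of a plane field by a generator of $\pi_3(S^2)$. We call this generator $+1$. Changing the grading of an object $y$ in a ball gives objects $y[w]$, and replacing a target $y$ by $y[w]$ replaces $\eta$ by $\eta+w$.

### 4.1. The action of the ball

Set $R_{d,w}=\widetilde H_d(\operatorname{Cont}(B^3,\xi_{st}+w))$. By Lemma 3.2, a class $u\in R_{d,w}$ can be inserted in a ball $B\subset M$. This gives a map
$$u_B:H_*E(M,\eta)\to H_{*+d}E(M,\eta+w).$$
Insertions in disjoint balls commute. The groups form local systems on the space of plane fields. If $M$ is connected, then an isotopy from $B$ to $B'$ carries $u_B$ to $u_{B'}$ by parallel transport.

**Lemma 4.1.** *Let $M$ be connected.*

1. *The kernel and image of $u_B$ are sub-local systems which do not depend on $B$.*
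2. *If $M$ is a ball with connected dividing set, then $\bigoplus_wH_*E(M,\eta+w)$ is freely generated over $R$ by the class of a graded tight structure.*

*Proof.* Since $S^2$ is simply connected, every loop of plane fields can be made constant on $B$. The map $u_B$ commutes with the monodromy of such loops, and (1) follows. For (2), Theorem 3.1(2) shows that the tight structure is a Darboux ball with a collar attached. By Giroux flexibility, this collar is invertible up to isotopy. ∎

When $M$ is a ball, the monodromy group is $\pi_4(S^2)=\mathbb Z/2$. We denote its generator by $\sigma$. The action of $R$ on the category of a disk is then well defined and central up to $\sigma$.

For a disk, let $\mathcal T(x,y)$ be free of rank one if there is a tight morphism from $x$ to $y$, and zero otherwise. Overtwisted composites are set to zero. Over $k$, this is the universal cover of the contact category defined in [HT]. Forgetting the grading of a morphism gives a functor $H_0\mathcal C\to\mathcal T$.

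We also need the action of the ball at the chain level. Delete a Darboux ball from $M$, and choose on the new sphere a window which is a disk with two marked points. Let $\mathcal R$ be its category and $r$ the object already present. By Lemma 3.2, $E(M)$ becomes an $\mathcal R$-module whose value on $r[w]$ is $E(M,\eta+w)$. Lemma 4.1(2) says that this module is representable for a ball with connected dividing set.

### 4.2. The class $t$

From now on the coefficients are $k$ unless we say otherwise. In the disk with six marked points, the bypass triangle lifts to a sequence $\theta_i:x_i\to x_{i+1}$ with $x_{i+3}\cong x_i[1]$. The ball from $x_i$ to $x_{i+2}$ has disconnected dividing set, so $\mathcal C(x_i,x_{i+2})$ is acyclic. Hence the Massey product
$$\tau_i=\langle\theta_{i+2},\theta_{i+1},\theta_i\rangle\in H_1\mathcal C(x_i,x_i[1])\cong R_{1,1}$$
is defined without indeterminacy. The identity $\tau_{i+1}\theta_i=\theta_{i+3}\tau_i$ and Lemma 4.1(2) show that all the $\tau_i$ give the same element of $R_{1,1}$ up to $\sigma$.

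**Definition 4.2.** Let $t\in R_{1,1}$ be this element. Inserting it in an identity morphism gives $t_x\in H_1\mathcal C(x,x[1])$. Let $\mathbb E(M)$ be the mapping telescope of the $\mathcal R$-module $E(M)$ along $t_r,t_{r[1]},\dots$, formed on each component of $M$. Its homology is $\mathbb H_*(M,\eta)$. The *stable contact category* $\mathcal X(\Sigma)$ is the dg localization of $\mathcal C(\Sigma)$ at the maps $t_x$.

**Proposition 4.3.**

1. *Insertion of $t$ in any ball is invertible on $\mathbb H_*(M)$. In particular, $\mathbb E(M)$ is an $\mathcal X(\Sigma)$-module for every window $\Sigma$.*
2. *$H_*\mathcal X(\Sigma)(x,y)=\mathbb H_*(\Sigma\times[0,1];x,y)$.*
3. *Bypass triangles are distinguished in $\mathcal X(\Sigma)$.*
4. *Proposition 3.4 holds with $\mathbb E$ and $\mathcal X$ in place of $E$ and $\mathcal C$.*

*Proof.* Insertion of $t$ is a map of direct systems. By Lemma 4.1(1), it has the same kernels and images as the structure maps. This proves (1).

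The telescope of $\mathcal C(x,-)\to\mathcal C(x[-1],-)\to\cdots$ is local by (1). It is therefore the localization of $\mathcal C(x,-)$, which proves (2).

Every bypass triangle is obtained from the one in the disk with six points by extending by an invariant structure. So (3) follows from Lemma 2.2.

For (4), take telescopes in Proposition 3.4, one on each component of $M'$. By (1), the result on $M$ is $\mathbb E(M)$. The Hochschild homology of a local bimodule is unchanged by localizing the category. ∎

Set $\Lambda=\mathbb H_*(B^3,\xi_{st})$. Exchanging two balls of odd Hopf invariant is the non-trivial loop in $\Omega^3S^2$, and this exchange preserves the class $t\times t$. Thus $\sigma t^2=t^2$, and $\sigma$ acts trivially after localization. It follows that $\Lambda$ is a commutative graded ring which acts centrally on the stable category of a disk. By Lemma 4.1(2), there is an isomorphism of $\mathcal T$-bimodules
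$$H_*\mathcal X(x,y)=\bigoplus_w\Lambda t^w\otimes\mathcal T(x,y[-w]). \tag{4.1}$$
For each pair $x,y$, at most one summand is non-zero.

## 5. Comparison between categories associated to disks

So far $\Lambda$ could be zero, or very large. In this section we determine it.

**Theorem 5.1.** *$\Lambda=k$, concentrated in degree zero.*

### 5.1. A tower of disks

Let $K_1\subset(S^3,\xi_{st})$ be the Legendrian unknot with $tb=-1$, and let $K_{n+1}$ be a stabilization of $K_n$, with alternating signs. Choose nested standard neighborhoods $N_n$, with complements $V_n$. We write $N_n=S^1\times\Delta$ with the form (3.1), where $\Delta$ is a disk in the $(s,z)$-plane with a flat side on $s=0$. Choose convex meridian disks $D_1\subset D_2\subset\cdots$ of the solid tori $V_n$, with $\partial D_n$ on the flat side. The disk $D_n$ has $2n$ marked points. Take $\eta=\xi_{st}$.

The dividing set of the annulus $D_{n+1}\setminus D_n$ consists of $2n$ crossing arcs and one boundary-parallel arc. The symmetry $\varphi\mapsto\varphi+2\pi/n$ of $N_n$ lets us put this arc in any region of the appropriate sign. Thus $D_{n+1}$ is obtained from $D_n$ by attaching a square, with one of its two tight dividing sets, along any side we like. We choose the sides so that the squares form the quadrangulation of B. Cooper's zig-zag arc diagram [C, §6.1].

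Extension over the annuli gives functors $\mathcal C(D_n)\to\mathcal C(D_{n+1})$. They are fully faithful on $\mathcal T$, since after rounding the extension does not change the contact ball. In this section $\mathcal C$, $\mathcal X$ and $\mathcal T$ denote the colimits over $n$, and $\mathcal T[w]$ denotes the bimodule $\mathcal T(-,-[w])$.

### 5.2. Rigidity

**Proposition 5.2.** *With integer coefficients, $HH^i(\mathcal C,\mathcal T[w]\otimes\Pi)=0$ for every $i\ge1$, every $w$ and every abelian group $\Pi$.*

*Proof.* Cutting $V_n$ along $D_n$ gives a ball $B_n$. The complex $E(B_n;y,x)$ is a $\mathcal C(D_n)$-bimodule and an $\mathcal R$-module. As an $\mathcal R$-module it is zero or representable. Let $\mathcal S_w=\mathcal T(-,r[w])$ be the rank one $\mathcal R$-module supported at $r[w]$, and set
$$\mathcal N_n^w=E(B_n)\otimes_{\mathcal R}\mathcal S_w.$$
This bimodule is concentrated in degree zero. Its value is $\mathbb Z$ when $B_n$ has a tight structure with the prescribed gradings, and zero otherwise. Changing $w$ shifts one of its variables.

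**First.** We show that $\mathcal N^0_n$ is dual to $\mathcal T$, compatibly with $n$. Define a pairing
$$\mathcal T(x,y)\otimes\mathcal N_n^0(y,x)\to\mathbb Z$$
by assigning $1$ to two tight balls exactly when their union $V_n$ is tight. This gives a bimodule map $\mathcal N_n^0\to\mathcal T^\vee$.

Let $f:x\to y$ be tight. By (3.1), a copy of $N_n$ attached along the side of $D_n\times[0,1]$ fits in an arbitrarily small neighborhood of that side. So the union is a tight ball, and it embeds in the tight $S^3$. The complement is a tight structure $f^*$ on $B_n$ such that $f\cup f^*\cup N_n$ is tight.

Tight structures on $V_n$ are determined by their relative Euler class [H], so $f\cup f^*$ is isotopic to $\xi_{st}|_{V_n}$. The group $\pi_3(S^2)$ acts freely on homotopy classes of plane fields on a solid torus. Hence $f^*$ admits the prescribed grading, and it pairs to $1$ with $f$.

There are no other tight balls $B_n$. Indeed, the side of $B_n$ differs from the side of $D_n\times[0,1]$ by a rotation. So the two balls have the same finite number of pairs of dividing sets, in the given Euler class, with connected boundary. The pairing is therefore perfect.

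Finally, $f^*$ remains tight after extension to $B_{n+1}$, since the extension lies in the same tight $S^3$. So $\mathcal N^w=\operatorname{colim}_n\mathcal N^w_n$ is dual to a shift of $\mathcal T$, and every shift occurs.

**Second.** By Propositions 3.4 and 3.5,
$$\mathcal C\otimes_{\mathcal C\otimes\mathcal C^{op}}\mathcal N^w\simeq\big(\operatorname{hocolim}_nE(V_n)\big)\otimes_{\mathcal R}\mathcal S_w\simeq E(S^3)\otimes_{\mathcal R}\mathcal S_w.$$
The complement of a Darboux ball in $S^3$ is a ball, so the $\mathcal R$-module $E(S^3)$ is represented by $r$. The right-hand side is thus $\mathbb Z$ in degree zero if $w=0$, and zero otherwise. Applying $\operatorname{RHom}(-,\Pi)$ proves the proposition. ∎

### 5.3. The triangulated envelope

The following theorem is the only input about triangulated categories of disks that we need.

**Theorem 5.3** (K. Honda and Y. Tian [HT]). *For a disk with any number of marked points and any Euler class, there is a fully faithful functor from $\mathcal T$ to the homotopy category of bounded complexes of projective modules over a $k$-algebra. It commutes with shifts and takes bypass triangles to distinguished triangles.*

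Let $\mathcal W_n$ be the dg category formed by these complexes for $D_n$. Define $\mathcal W(x,y)$ to be the ultraproduct over $n$ of the complexes $\mathcal W_n(x,y)$, for a fixed non-principal ultrafilter. Ultraproducts are exact and $k$ is finite. So $\mathcal W$ is a dg category over $k$ with the objects of $\mathcal T$, bypass triangles are distinguished in it, and
$$H_j\mathcal W=\mathcal T[-j]. \tag{5.1}$$

A tight dividing set on $D_n$ is *basic* if it meets each arc of the quadrangulation once. If a dividing set meets an arc three or more times, then a subarc determines a bypass triangle whose other two vertices meet the arcs in fewer points. So every dividing set is obtained from basic ones by iterated bypass triangles; compare [C, §5.3].

By [Ma, Thm. 1.1] and the description of the zig-zag algebra in [C, §6.1], the ungraded contact category on the basic dividing sets is the incidence category of a poset $P_n$. Its elements are the subsets of $\{1,\dots,n-1\}$ of a fixed size, thought of as configurations of particles. A relation moves some particles from odd sites to adjacent empty even sites.

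The moves in any chain use disjoint edges of the path $1,\dots,n-1$. So the order complex triangulates the cube complex of particles on a path. This complex is contractible, as one sees by pushing the particles to the left one at a time. Hence $P=\bigcup_nP_n$ is contractible. In particular, the basic objects can be graded so that their full subcategory in $\mathcal T$ is $k[P]$.

By (5.1), their full subcategory in $\mathcal W$ has homology in degree zero only, so it is quasi-equivalent to $k[P]$. Since these objects generate, $\mathcal W$ embeds in the category of twisted complexes over $k[P]$.

### 5.4. Proof of Theorem 5.1

**First.** By Lemma 2.1, Proposition 5.2 and (5.1), the functor $H_0\mathcal C\to\mathcal T$ lifts to an $A_\infty$-functor $F:\mathcal C\to\mathcal W$. The category of $D_3$ contains the triangle which defines $t$, and $F$ preserves its Massey products. In $\mathcal W$ the triangle is distinguished and the indeterminacy is again zero. So $F(\tau_i)$ is an isomorphism between non-zero objects for all $i$. Therefore $t$ is not nilpotent, and $\Lambda\neq0$.

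**Second.** We construct a functor in the other direction. By (4.1), the restriction of $H_j\mathcal X$ to the basic objects is the bimodule $k[P]\otimes\Lambda_j$. Its Hochschild cohomology is $H^*(|P|;\Lambda_j)$ [GS], which vanishes in positive degrees. So Lemma 2.1 lifts the tight morphisms to a functor $k[P]\to\mathcal X$. This extends to an exact functor $G$ from $\mathcal W$ to twisted complexes over $\mathcal X$.

We claim that $Gx\cong x$ for every $x$, and that the maps
$$\Lambda\otimes H_*\mathcal W(x,y)\to H_*\mathcal X(x,y) \tag{5.2}$$
induced by $G$ are isomorphisms. Both statements hold for basic objects and their shifts. We argue by induction on the number of intersections with the quadrangulation.

Let $x\xrightarrow{f}y\to z$ be a bypass triangle for which the claim is known on $x$ and $y$. If $f\ne0$, then $Gf$ and $f$ both generate the same free $\Lambda$-module, by (5.2) and (4.1). So in all cases $Gf=u(f)f$ for a unit $u(f)\in\Lambda_0$. By Proposition 4.3(3),
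$$Gz\cong\operatorname{Cone}(Gf)\cong\operatorname{Cone}(f)\cong z.$$
Since $\Lambda$ is central, the five lemma gives (5.2) for pairs involving $z$. This proves the claim.

**Third.** We now have $Gf=u(f)f$ for every tight morphism $f$, and $u(gf)=u(g)u(f)$ whenever $gf$ is tight. Thus $f\mapsto f\otimes u(f)$ is an integral Hochschild 1-cocycle with values in $\mathcal T\otimes\Lambda_0^\times$. It is a coboundary by Proposition 5.2. After rescaling the isomorphisms $Gx\cong x$, we may assume that $u=1$.

Now $GF$ and the localization functor $\mathcal C\to\mathcal X$ agree on $H_0$. By (4.1), each $H_j\mathcal X$ is a product of bimodules to which Proposition 5.2 applies. So Lemma 2.1 shows that the two functors agree on all homology.

Consequently, the map $R_{d+j,j}\to\Lambda_d$ factors through $H_{d+j}\mathcal W(x,x[j])$. This group is $k$ if $d=0$ and zero otherwise. Since $\Lambda_d$ is the increasing union of the images of these maps, $\Lambda$ is at most one-dimensional and lies in degree zero. It is non-zero by the first step. ∎

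**Corollary 5.4.** *Let $Q\subset M$ be a properly embedded disk whose boundary meets $\Gamma$ in two or four points. If the Euler number of $\eta$ on $Q$ is not that of a tight dividing set, then $\mathbb E(M)\simeq0$. Otherwise $\mathbb E(M)\simeq\mathbb E(M')$, where $M'$ is cut along $Q$ and carries that dividing set on both copies of $Q$.*

*Proof.* In the first case every object of $\mathcal X(Q)$ is zero. In the second there is one non-zero object up to shift and isomorphism, and its endomorphism algebra is $\Lambda=k$. Apply Proposition 4.3(4). ∎

## 6. Comparison to Heegaard–Floer homology

In this section we prove Theorems A and B. By Lemma 3.2, a closed manifold may be replaced by the complement of a ball. So let $(M,\Gamma)$ be a connected balanced sutured manifold.

Choose an admissible *nice* Heegaard diagram $(S,\alpha,\beta)$ with $g\ge2$ curves of each kind [SW, J]. This means that the regions $\Omega_1,\dots,\Omega_\ell$ which miss $\partial S$ are bigons and rectangles. In such a diagram, the non-negative domains of Maslov index one are exactly the empty embedded bigons and rectangles, and each contributes $1$ to the differential [SW, J, OSS].

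The $\alpha$-handles are attached below $S\times[-1,1]$, on the side of $R_-$, and the $\beta$-handles are attached above. The diagram $(S,\beta,\alpha)$ computes the Floer homology of $(-M,-\Gamma)$.

### 6.1. Generators

Drill a vertical arc $T_i$ through each $\Omega_i$, and put a meridional suture on each tube. Call the result $M^\circ$ and its Heegaard surface $S^\circ$.

Every region of $S^\circ$ meets the boundary. So cutting $M^\circ$ along product disks leaves product balls, together with the union of the $\alpha$-handles and the $\beta$-handles. These handles are glued along one horizontal square $Q_q$ for each $q\in\alpha\cap\beta$. The sutures cross $\partial Q_q$ at its four corners. In particular, $M^\circ$ is a handlebody, and $Spin^c$ structures on it are determined by Euler numbers on these disks.

Coorient $Q_q$ upwards. Call it *vacant* if its positive region is connected. Its Euler number is then $-1$, as for the horizontal plane field. Call it *occupied* if its negative region is connected, so that its Euler number is $+1$.

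On an $\alpha$-handle, the two faces lie in $R_-$ and the exposed part of the rim lies in $R_+$. A vacant square continues the rim, while an occupied square joins the two faces. So the dividing set of the handle is connected if and only if exactly one of its squares is occupied. The same is true of a $\beta$-handle.

Thus all the balls have connected dividing sets exactly when the occupied squares form a generator $\mathbf x\in\mathbb T_\alpha\cap\mathbb T_\beta$. Let $\xi_{\mathbf x}$ be the union of the tight structures on these balls. Corollary 5.4 and Theorem 5.1 give the lemma below.

**Lemma 6.1.** *If $\zeta\simeq\xi_{\mathbf x}+d$ for a generator $\mathbf x$, then $\mathbb H_*(M^\circ,\zeta)$ is $k$ in degree $d$. For every other plane field $\zeta$ it is zero.*

### 6.2. Filling in the arcs

Slide the endpoints of $T_i$ through $R_\pm$ onto $\Gamma$. Its tube becomes an annular window with two marked points at each end. Let $\Gamma_n$ be the dividing set consisting of two crossing arcs with $n$ twists. The two Legendrian stabilizations of $T_i$ are bypass moves, which lie in triangles
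$$\Gamma_{n-1}\xrightarrow{\psi_\pm}\Gamma_n\longrightarrow\mu_\pm .$$
Each $\mu_\pm$ consists of the core circle and a boundary-parallel arc at each end, and the two have opposite signs; see [LY]. We label them so that $\mu_+$ gives the sutures of $M^\circ$.

The moves $\psi_+$ and $\psi_-$ can be performed in disjoint sub-annuli, which gives a commutative square. By Proposition 4.3(3), its total cone is the concatenation of $\mu_+$ and $\mu_-$. This contains a contractible curve, so it is zero.

Arrange these squares in a grid indexed by $(a,b)\in\mathbb Z^2$, with $\Gamma_{a+b}$ at the vertex $(a,b)$. A grading of the source of a morphism extends over the morphism, uniquely up to a contractible choice. Since the grid is contractible, it lifts to graded objects $\Gamma_{a,b}$. We take $\Gamma_{0,0}$ to bound a graded standard neighborhood of $T_i$.

Because the total cones vanish, the cone of $\psi_+:\Gamma_{a-1,b}\to\Gamma_{a,b}$ is a graded object $\mu_+(a)$ independent of $b$. Likewise, the cones of $\psi_-$ are graded objects $\mu_-(b)$.

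Let $\lambda_i$ be the loop $\psi_+\psi_-^{-1}$ of plane fields along the $i$th annulus. Changing gradings by $\lambda_i$ has the effect
$$\Gamma_{a,b}\mapsto\Gamma_{a+1,b-1},\qquad\mu_+(a)\mapsto\mu_+(a+1),\qquad\mu_-(b)\mapsto\mu_-(b-1).$$

Let $m_i$ be the oriented boundary of $\Omega_i$, viewed as a meridian of $T_i$. Then $\lambda_i$ changes the Euler class by $2\operatorname{PD}(m_i)$. To check the sign, note that $M^\circ$ is the complement of arcs which are positively transverse from $R_-$ to $R_+$. The stabilization $\psi_-$, which $\mu_+$ absorbs, is the one preserving this transverse push-off [SV]. Its rotation number is two less than that of $\psi_+$.

For $a\in\mathbb Z^\ell$, define the iterated mapping telescope
$$\Theta_a=\operatorname*{hocolim}_{b_1,\dots,b_\ell}\ \mathbb E(M^\circ;\Gamma_{a_1,b_1},\dots,\Gamma_{a_\ell,b_\ell}).$$
The squares in the $i$th window define a chain map $U_i$ which raises $a_i$. These maps commute strictly, because the windows are disjoint. Two operations on $\Theta$ have geometric meanings.

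- Taking the cone of $U_i$ places $\mu_+(a_i)$ on the $i$th window.
- Taking the colimit along $U_i$ fills in the arc $T_i$. This is Proposition 3.5, applied to a staircase in the grid.

Let $\eta_a$ be the plane field on $M^\circ$ determined by $\eta$ and the objects $\mu_+(a_i)$. Then
$$\operatorname{gr}_a\Theta\simeq\mathbb E(M^\circ,\eta_a),\qquad\operatorname*{colim}_aH_*(\Theta_a)=\mathbb H_*(M,\eta). \tag{6.1}$$

By admissibility, there is a linear function $\omega:\mathbb Z^\ell\to\mathbb Z$ with positive coefficients which vanishes on periodic domains.

**Lemma 6.2.** *$\Theta_a$ is acyclic when $\omega(a)\ll0$.*

*Proof.* Start the $i$th telescope at $b_i=-a_i$. It is then built from $\Gamma_{a_i,-a_i}$ and the objects $\mu_-(b)$ with $b>-a_i$. So $\Theta_a$ is built from the complexes of $2^\ell$ fixed sutured structures on the handlebody, with plane fields changed by $\prod\lambda_i^{c_i}$ for vectors $c\le a$.

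By Proposition 3.4, such a complex is acyclic unless its Euler numbers on a system of meridian disks are those of tight dividing sets. This confines $\sum c_im_i$ to a finite subset of $H_1(M^\circ)$. The kernel of $\mathbb Z^\ell\to H_1(M^\circ)$ consists of the periodic domains, so $\omega(c)$ is bounded. Since $\omega(c)\le\omega(a)$, the lemma follows. ∎

Lemma 2.3 now provides a minimal model of $\Theta$. By Lemma 6.1, its generators are the pairs $(\mathbf x,a)$ for which $\eta_a\simeq\xi_{\mathbf x}+d$ for some integer $d=d(\mathbf x,a)$. This integer is the degree of the generator.

Suppose that $(\mathbf x,a)$ is a generator and $D=\sum n_i\Omega_i$. Comparing Euler numbers on the squares shows that $(\mathbf y,a-D)$ is a generator exactly when
$$\mathbf x-\mathbf y=\sum_{q}\sum_i n_i\,(m_i\cdot Q_q)\,q .$$
The curve $m_i$ crosses $Q_q$ upwards where it turns from $\alpha$ to $\beta$, and downwards where it turns from $\beta$ to $\alpha$. So the right-hand side is $\partial(\partial D\cap\alpha)$. The condition says that $D$ is a domain from $\mathbf x$ to $\mathbf y$ in $(S,\beta,\alpha)$.

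Away from the occupied squares and their handles, $\xi_{\mathbf x}$ is homotopic to the horizontal plane field. So its extension over the tubes represents the usual $Spin^c$ structure of $\mathbf x$. The fields $\eta_a$ run through all the $Spin^c$ structures on $M^\circ$ which extend to $\mathfrak s_\eta$. Therefore the pairs $(\mathbf x,a)$ are exactly the generators of the totally twisted Floer complex in $\mathfrak s_\eta$. The differential of the minimal model has the form
$$\partial(\mathbf x,a)=\sum_{D\ge0,\ D\ne0}c(\mathbf x,a,D)\;U^D\,(\mathbf y,a-D),\qquad c(\mathbf x,a,D)\in k. \tag{6.2}$$

### 6.3. Bigons and rectangles

**Proposition 6.3.** *If $D$ is an empty embedded bigon or rectangle from $\mathbf x$ to $\mathbf y$, then $c(\mathbf x,a,D)=1$ and $d(\mathbf x,a)-d(\mathbf y,a-D)=1$.*

*Proof.* Set $U_i=1$ for the regions in $D$. For the other regions set $U_i=0$ and fix $a_i$. The resulting complex computes the stable homology of the manifold $M'$ in which only the arcs through $D$ have been filled in.

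Its generators correspond to the domains from $\mathbf x$ which are supported in $D$. Since $D$ is empty, the boundary of such a domain lies in the sides of $D$. So the domain is $0$ or $D$, and there are just two generators. It suffices to prove that $\mathbb E(M')$ is acyclic.

The manifold $M'$ contains a plate, the thickening of a neighborhood of $D$. The $\alpha$-handles are attached to its bottom along strips, one for each arc of $\alpha$ in this neighborhood. The $\beta$-handles are attached to its top in the same way. Each strip is a disk which meets the sutures four times.

A strip is homologous to the sum of the squares along it. Comparison with the horizontal plane field shows that its Euler number is $+1$ if it passes through a point of $\mathbf x$, and $-1$ otherwise. So the occupied strips are exactly those along the sides of $D$.

Cut out the plate using Corollary 5.4. Its dividing set is obtained from its equator by surgery along the occupied strips. For a bigon, the two strips cross twice, so their ends are unlinked on the equator. Surgery along the first gives two circles, and the second strip meets only one of them. For a rectangle, surgery along the two $\alpha$-strips gives three circles, and the $\beta$-strips miss the middle one. In both cases the dividing set is disconnected. So the plate has acyclic complex, and hence so does $M'$. ∎

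### 6.4. Gradings

The next proposition is a version of the relation between the Maslov index and plane fields found by Y. Huang and V. Ramos [HR]. As in R. Krutowski's treatment of the index formula [K], the constants are fixed by bigons and rectangles.

**Proposition 6.4.** *For every domain $D=\sum n_i\Omega_i$ from $\mathbf x$ to $\mathbf y$,*
$$d(\mathbf x,a)-d(\mathbf y,a-D)=\operatorname{ind}(D).$$

*Proof.* Let $\mathcal B$ be the space of $g$-element subsets of $S$ with a tangent line at each point. Let $K$ be the kernel of $\pi_1\mathcal B\to\pi_1\operatorname{Sym}^gS=H_1(S)$. It is normally generated by two local loops: the half-turn of one line, and the exchange of two nearby points with parallel lines. So a conjugation-invariant homomorphism $K\to\mathbb Z$ is determined by two integers. Call it *universal* if these integers do not depend on the diagram.

Make $\alpha$ and $\beta$ orthogonal. Lift $\mathbb T_\alpha$ to $\mathcal B$ by tangent lines and $\mathbb T_\beta$ by normal lines. Then $\partial D$ determines a loop in $K$. A point of $\mathcal B$ is a totally real subspace of $T\operatorname{Sym}^gS$. The first Chern class vanishes on $\pi_2\operatorname{Sym}^gS$ because $S$ has boundary. Hence $\operatorname{ind}(D)$ is the value on $\partial D$ of a universal homomorphism, the Maslov index.

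There is a second such homomorphism. Model an occupied square by a plane field which is horizontal outside a small disk and invariant under a half-turn. Placing this model at each point, aligned with its line, maps $\mathcal B$ to the space of plane fields along $S$ which are horizontal near $\partial S$. The fundamental group of that space is a central extension of $H_1(S)$ by $\pi_3(S^2)=\mathbb Z$. So we obtain a universal homomorphism $h:K\to\mathbb Z$.

Represent $\xi_{\mathbf x}$ by a plane field which is horizontal on the vacant squares and equal to the model on the occupied ones. Each handle then carries one fixed plane field, rotated to face its occupied square, up to a change of Hopf invariant. By the cyclic symmetry of the handle, this change does not depend on which square is occupied. Rotating the handles along $\partial D$ therefore shows that $\xi_{\mathbf x}$ is obtained from $\xi_{\mathbf y}$ by inserting the loop of plane fields $\partial D$ along $S^\circ$.

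On the other hand, $\eta_a$ is obtained from $\eta_{a-D}$ by inserting $\prod\lambda_i^{n_i}$. Both loops have class $\sum n_im_i$ in $H_1(S^\circ)$. Their quotient is thus an integer, and this integer is the difference of degrees. It may be computed after filling the holes of $S^\circ$, where each $\lambda_i$ becomes an integer $\kappa$ independent of the diagram. So
$$d(\mathbf x,a)-d(\mathbf y,a-D)-\operatorname{ind}(D)=\kappa\sum_in_i+h'(\partial D)$$
for a universal homomorphism $h'$.

By Proposition 6.3, the left-hand side vanishes for every empty embedded bigon and rectangle in every admissible nice diagram. The boundary of a bigon is conjugate to a half-turn, and there are empty bigons made of one region and of two regions. So $\kappa=0$ and $h'$ vanishes on the half-turn. The boundary of an empty rectangle is conjugate to an exchange. Hence $h'=0$. ∎

### 6.5. Proofs of the main theorems

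*Proof of Theorem A.* By (6.1), $\mathbb H_*(M,\eta)$ is the homology of the minimal model with every $U_i$ set to $1$. Its generators are those of the totally twisted Floer complex, and by Proposition 6.4 its relative grading is the Maslov grading. So only non-negative domains of index one can contribute to (6.2). These are the empty embedded bigons and rectangles, and each has coefficient $1$ by Proposition 6.3. The minimal model is therefore the twisted Floer complex of $(S,\beta,\alpha)$ in $\mathfrak s_\eta$. ∎

*Proof of Theorem B.* Overtwisted objects and morphisms already vanish in $\mathcal C(\Sigma)$. The rest of (1), and statement (3), are contained in Proposition 4.3. Statement (2) is Proposition 4.3(2) together with Theorem A for $\Sigma\times[0,1]$. ∎

## 7. Glossary of notation

| Symbol | Meaning |
|---|---|
| $\operatorname{Cont}(M,\eta)$, $E(M)$ | graded contact structures and their reduced chains, §3.1 |
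| $\mathcal C(\Sigma)$ | chains on the topological contact category modulo overtwisted objects, Def. 3.3 |
| $R$, $\mathcal R$ | homology of the ball, and category of the disk with two points, §4.1 |
| $\mathcal T$ | graded category of tight structures over a disk, §4.1 |
| $t$, $\mathbb E$, $\mathbb H$, $\mathcal X$ | the Massey product, and the stable complex, homology and category, Def. 4.2 |
| $\Lambda$ | stable homology of the ball, §4.2 |
| $\mathcal W$, $P$ | limit of the Honda–Tian categories, and poset of basic objects, §5.3 |
| $M^\circ$, $\Theta$ | drilled manifold and filtered complex, §§6.1–6.2 |
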